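\documentclass[reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\newcommand{\E}{\mathbb E}
\newcommand{\OO}{\mathcal O}
\newcommand{\LL}{\mathcal L}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fd}{\mathfrak d}
\newcommand{\fr}{\mathfrak r}
\newcommand{\fn}{\mathfrak n}
\newcommand{\per}{\operatorname{per}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\ep}{\varepsilon}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\begin{document}

\title{Sums of seven squares from polylogarithms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Sums of squares, Dirichlet $L$-value, subexponential algorithm, polylogarithm, algebraic $K$-theory, smooth number}
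\subjclass{Primary: 11E25, 11Y16, Secondary: 11G55, 11R70, 19F27}

\begin{abstract}
Assuming the generalized Riemann hypothesis, we show that the number of representations of $n$ as a sum of seven squares can be computed in time subexponential in $\log n$. Earlier methods take about $n^{1/2}$ steps. The proof uses index calculus for polylogarithms of weight at most four, and recovers $K_4$ of an imaginary quadratic ring of integers, away from a fixed finite set of primes, from $p$-adic periods.
\end{abstract}

\maketitle

\section{Introduction}

Let $\square_k(n)$ be the number of integer solutions of
$$n=x_1^2+\dots+x_k^2.$$
For $k=2,4,6,8$, the classical formulas express $\square_k(n)$ as a divisor sum; for instance,
$$\square_4(n)=8\sum_{d\mid n,\ 4\nmid d}d,\qquad \square_8(n)=16\sum_{d\mid n}(-1)^{n+d}d^3.$$
They solve the counting problem in a strong sense, since they make it no harder than factoring $n$.

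Milne \cite{M} extended these two identities to $4m^2$ and $4m(m+1)$ squares, and Rosengren \cite{R} derived the extensions from elliptic pfaffians. For $m>1$, the number of terms grows like a power of $n$. Nevertheless, for every even $k$ the counting problem still reduces to factoring. This was proved by Bruin \cite{Bru} under the generalized Riemann hypothesis (GRH), building on \cite{CE}.

Odd $k$ is a different matter. Gauss expressed $\square_3(n)$ as a class number, which can be found in subexponential time by the algorithm of Hafner and McCurley \cite{HM}. The largest odd $k$ for which $\square_k(n)$ equals the singular series is $k=7$. If, say, $n\equiv1,2\bmod 4$ is squarefree, and $\chi$ is the character of $\Q(\sqrt{-n})$, of conductor $D=4n$, then the formula of Eisenstein and Smith reads
\begin{equation}\label{seven}
\square_7(n)=-28\,L(-2,\chi)=\frac{28D^2}{3}\sum_{a=1}^{D}\chi(a)B_3(a/D).
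\end{equation}
One can evaluate this in time $n^{1/2+o(1)}$, either from the functional equation or by summing $\square_6(n-x^2)$ over $x$. We know of no faster method in the literature. Our main result is the following.

\begin{theorem}\label{main}
Assume GRH. There is a probabilistic algorithm that computes $\square_7(n)$, with error probability at most $1/3$, in time
$$\exp\big(O((\log n)^{2/3}(\log\log n)^{1/3})\big).$$
\end{theorem}

By GRH we mean the Riemann hypothesis for Hecke $L$-functions. Write $\mathbf L(x)=\exp\sqrt{\log x\log\log x}$. We deduce Theorem \ref{main} from a more precise statement.

\begin{theorem}\label{two}
Assume GRH. Let $F$ be the imaginary quadratic field of discriminant $-D$ and $\chi$ its character. There is an absolute constant $p_0$ such that the following can be done by bounded-error probabilistic algorithms in time $\mathbf L(D)^{O(1)}$.

\emph{(a)} Find a positive integer divisible by every prime $p>p_0$ that divides $L(-2,\chi)$.

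\emph{(b)} Given a prime $p$ with $p_0<p\leq D^3$, find the structure of $K_4(\OO_F)\otimes\Z_p$, and hence the exact power of $p$ in $L(-2,\chi)$.
\end{theorem}

Between (a) and (b) one must extract the small prime factors of a large integer. For this we quote the hyperelliptic smoothness test of Lenstra, Pila and Pomerance \cite[Theorem 1.1]{LPP1}, which is the source of the exponent $2/3$. Its main ingredients are proved in \cite{LPP1,LPP2}; the announced third part of that series seems not to have appeared. Theorem \ref{two} does not depend on it. With the conjectured running time of the elliptic curve method, the bound in Theorem~\ref{main} becomes $\mathbf L(n)^{O(1)}$.

Let us describe the proof. Class groups are computed by collecting smooth numbers \cite{HM,BPW}. We collect smooth solutions of $a+b=c$, and show that their polylogarithms span a large space over $\Q$. The denominators of the resulting trilogarithm identities give (a). We are unable to show that the same polylogarithms span over $\Z$, so these denominators may be far too large. Part (b) avoids that question. We go up to weight four, where a reciprocity law shows that $K_4$ is encoded in certain $p$-adic periods. To compute a period, a spanning set over $\Q$ is enough.

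Several ingredients have a history. Steinberg relations among $S$-units were used to compute $K_2$ by Bass and Tate \cite{BT} and by Belabas and Gangl \cite{BG}. The search for polylogarithm identities among solutions of the $S$-unit equation goes back to Zagier \cite{Z}; see \cite{GGY} for recent computations in weight three. Dan-Cohen and Wewers \cite{DW} use such searches, whose termination is conjectural, to compute $p$-adic periods. Kupers, Rudenko and Sierra \cite{KRS} have shown that multiple polylogarithms span the motivic Lie coalgebra of a number field, whereas we need classical polylogarithms whose arguments are smooth and easy to find. Smooth solutions of $a+b=c$ over $\Z$ were counted by Lagarias and Soundararajan \cite{LS} and by Harper \cite{H}. Our use of auxiliary primes is in the spirit of Kolyvagin \cite{Ko}.

We make no claim of practicality. Nor does the method reach odd $k\geq9$, where cusp forms enter.

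\section{Preliminaries}

\subsection{Notation}
We assume GRH throughout, and take $D$ large. Then $L(-2,\chi)$ is a negative integer of absolute value less than $D^3$. Let
$$Y=D^{c_1},\qquad X=Y^{c_2},\qquad y=\mathbf L(X),$$
where first $c_1$ and then $c_2$ are chosen as large absolute constants. Thus $y=\mathbf L(D)^{O(1)}=Y^{o(1)}$. Exponents in $Y^{O(1)}$ may have either sign and never depend on $c_2$. A number, ideal or lattice is called \emph{small} if its height is $Y^{O(1)}$.

By $K$ we denote one of the fields
$$K'=F(\sqrt{-1},\sqrt2),\qquad K''=F(\sqrt2,\sqrt3).$$
It has degree $8$ and four complex places $v$, for each of which we fix an embedding $x\mapsto x_v$. We write $\OO$ for its ring of integers, $N$ for the norm and $U_S$ for the group of $S$-units. The residue $\rho$ of $\zeta_K$ at $1$ satisfies $D^{-O(1)}\leq\rho\leq(\log D)^{O(1)}$.

\subsection{Polylogarithms}
Mixed Tate motives over a number field $K$ are the finite-dimensional graded representations of a free graded Lie algebra \cite{DG}. Let $\LL=\bigoplus_{j\geq1}\LL_j$ be its graded dual, with cobracket $\delta$. It is functorial in $K$. We use the following facts.

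(M1) One has $\LL_1=K^\times\otimes\Q$, and the kernel of $\delta$ on $\LL_j$ is $K_{2j-1}(K)\otimes\Q$. Every closed element of $\wedge^2\LL$ is in the image of $\delta$. For our fields and $j\geq2$, Borel's theorem shows that the $\psi$-eigenspace of the kernel is a line if $\psi(-1)=(-1)^{j-1}$, and zero otherwise.

(M2) For $x\neq0,1$ there are elements $\{x\}_j\in\LL_j$, where $\{x\}_1$ is the class of $(1-x)^{-1}$ and $\delta\{x\}_j=\{x\}_{j-1}\wedge x$. For $j\geq 2$ there are linear maps $P_v:\LL_j\to\R$ with $P_v\{x\}_j=P_j(x_v)$, Zagier's single-valued polylogarithm. On $\ker\delta$ they give the Borel regulator up to a constant, so they are jointly injective on $\ker\delta\otimes\R$. See \cite{BD}.

(M3) A graded representation over $\Q_p$ has a realization as a representation of the absolute Galois group $G_K$. Let $G^{(3)}\subset G_K$ be the subgroup acting trivially on all motives with graded pieces among $\Q_p,\Q_p(1),\Q_p(2)$. Each $\xi\in\LL_3$ gives, as a matrix entry, a homomorphism $G^{(3)}\to\Q_p(3)$. For $\xi=\{x\}_3$ its values lie in $\Z_p(3)$, since they are leading coefficients in the Magnus expansion of elements of the pro-$p$ fundamental group of $\mathbb P^1\setminus\{0,1,\infty\}$.

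(M4) Fix a prime $\fp\mid p$. Motives unramified at $\fp$ are crystalline there. Pairing with the logarithm of the element that compares the Hodge and Frobenius splittings defines a $\Q_p$-linear map $\per$, with values in $K_\fp$, on the unramified part of $\LL_4\otimes\Q_p$. Let $\xi$ be the corner entry of an extension of $\Q_p$ by a representation with lowest piece $\Q_p(4)$. Suppose that, over $K_\fp$, the extension class is $\gamma+\gamma'$, where $\gamma$ comes from $\Q_p(4)$ and $\gamma'$ from a subrepresentation not involving $\Q_p(4)$. Then $\per\xi$ is the Bloch--Kato logarithm of $\gamma$. If $x$ and $1-x$ are units at $\fp$, then
\begin{equation}\label{coleman}
\per\{x\}_4=\mathrm{Li}_4(x)-\tfrac12\log x\,\mathrm{Li}_3(x)+\tfrac1{12}\log^2x\,\mathrm{Li}_2(x),
\end{equation}
with Coleman's polylogarithms. Both statements hold up to a universal sign. See \cite{CU,DW}, and \cite{O,AIK} for the underlying comparison theorem.

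\begin{lemma}\label{res}
There is an absolute constant $w\geq1$ that kills the kernel of the restriction of $H^1(G_K,\Q_p/\Z_p(3))$ to $G^{(3)}$, for all $p$.
\end{lemma}

\begin{proof}
The group $G_K/G^{(3)}$ is an extension of $\Gamma=\mathrm{Gal}(K(\mu_{p^\infty})/K)$ by two abelian layers, on which $\Gamma$ acts by the first and second power of the cyclotomic character. By inflation--restriction, its $H^1$ is killed by $w_1w_2w_3$, where $w_i=|H^0(G_K,\Q/\Z(i))|$. These numbers are bounded.
\end{proof}

\subsection{$K$-groups}
We refer to \cite[Chapter VI]{W} for the standard facts on $K$-groups of number fields. These include Suslin's description of $K_3$, Tate's formula for the $2$-rank of $K_2$, the vanishing of $K_4(\Z)$, and the comparison with Galois cohomology.

Let $p>p_0$ and let $\Sigma$ be the set of primes dividing $2Dp$. Write $G_\Sigma$ for the Galois group of the maximal extension of $\Q$ unramified outside $\Sigma$ and $\infty$, and put $T=\Z_p(3)\chi$. The cohomology of $T\otimes\Q_p$ vanishes, and
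\begin{equation}\label{Z}
\mathcal Z:=H^1(G_\Sigma,T\otimes\Q_p/\Z_p)=H^2(G_\Sigma,T)\simeq K_4(\OO_F)\otimes\Z_p.
\end{equation}
By the main conjecture of Iwasawa theory, $|\mathcal Z|$ is the $p$-part of $L(-2,\chi)$; see \cite{K}.

\section{Smooth values of linear forms}

We consider two systems $(\ell_1,\dots,\ell_s)$ of linear forms on $K^r$, namely
\begin{subequations}
\begin{gather}
\label{I}(a,\ c-a,\ c),\\
\label{II}(a,\ b,\ c,\ a-uc,\ b-c,\ a-b),
\end{gather}
\end{subequations}
where $u\in K^\times$ is small. Let $\Lambda\subset K^r$ be a small $\OO$-lattice and $\fd_i=\ell_i(\Lambda)$. Call a prime $\fp$ \emph{exceptional} if two of the induced forms $\Lambda/\fp\Lambda\to\fd_i/\fp\fd_i$ are proportional. The product of the exceptional primes is small.

Given numbers $X_i=XY^{O(1)}$, choose integers $\nu_i$ with $y\leq X_i^{1/\nu_i}\leq y^2$ such that the intervals $(X_i^{1/\nu_i},(eX_i)^{1/\nu_i}]$ are disjoint. Let $\mathcal P_i$ be the set of primes with norm in the $i$-th interval, from which we delete $(\log X)^{O(1)}$ primes, including the exceptional ones. Let $\fr_i$ be the product of $\nu_i$ primes from $\mathcal P_i$, all chosen uniformly and independently. Since $|\mathcal P_i|\gg X_i^{1/\nu_i}/\log X$ and $(\log X)^{\nu_i}=y^{O(1)}$, we have for every ideal $\mathfrak e$
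\begin{equation}\label{div}
\mathbb P(\mathfrak e\mid\fr_i)\leq y^{O(1)}/N\mathfrak e.
\end{equation}
Let $f_i$ be a monomial of degree at most $4$ in the valuations of $\fr_i$. For $a\in\fd_i$ put
$$w_i(a)=f_i(\fn)\,N\fn\;\mathbb P(\fr_i=\fn),\qquad\fn=a\fd_i^{-1}.$$
Then $0\leq w_i\leq y^{O(1)}$.

By a \emph{weight} we mean a smooth function $W$ on $(K\otimes\R)^r$ with three properties. It is supported where all $|\ell_i(z)_v|=X^{1/8}Y^{O(1)}$. Its derivatives of order $j\geq0$ are $\ll_j(X^{-1/8}Y^{O(1)})^j$. Finally, the image of $W\,dz$ under the map $t_i=\log(N\ell_i(z)/N\fd_i)$ has a constant density $\kappa(W)$ on the box $\prod_i[\log X_i-1,\log X_i+2]$.

\begin{proposition}\label{count}
For an absolute $\eta>0$,
$$\sum_{z\in\Lambda}W(z)\prod_iw_i(\ell_i(z))=\frac{\kappa(W)}{\rho^s\operatorname{covol}\Lambda}\,\E\Big(\mathfrak S\prod_if_i(\fr_i)\Big)+O(X^{r-\eta}).$$
Here $\mathfrak S=\prod_\fp\mathfrak S_\fp$ and $\mathfrak S_\fp=\mathbb P(\bigcap_iE_i)/\prod_i\mathbb P(E_i)$, where $E_i$ is the event $v_\fp(\ell_i(z))=v_\fp(\fd_i\fr_i)$ for a uniformly random $z\in\Lambda_\fp$.
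\end{proposition}

\begin{proof}
Let $H=X^{\eta_0}$, with $\eta_0$ a small absolute constant. Let $\vartheta(t)=Y\vartheta_0(Yt)$, where $\vartheta_0$ is a fixed Schwartz function whose Fourier transform is $1$ on $[-1,1]$. Dropping the index $i$, we compare $w$ with
$$w^\sharp(a)=\frac1\rho\,\E\bigg(f(\fr)\,\vartheta\Big(\log\frac{N\fn}{N\fr}\Big)\sum_{N\fq\leq H}\frac{c_\fq(\fr)c_\fq(\fn)}{\varphi(\fq)}\bigg),$$
where $c_\fq$ is Ramanujan's sum. By \eqref{div} and the divisor bound, $\E|c_\fq(\fr)|\leq X^{o(1)}$ and $|w^\sharp|\leq Y^{O(1)}$. Let $V$ be a smooth cutoff to the region $|a_v|=X^{1/8}Y^{O(1)}$. We claim that, for an absolute $\eta_1>0$ and all $\alpha\in K\otimes\R$,
\begin{equation}\label{unif}
\sum_{a\in\fd}V(a)\,(w-w^\sharp)(a)\,e^{2\pi i\Tr(\alpha a)}\ll X^{1-\eta_1}.
\end{equation}
Call $\alpha$ major if it lies within $H^{1/2}X^{-1/8}$ of a point defining a character of $\fd$ of conductor $\fq$, with $N\fq\leq H^{1/2}$.

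Let $\alpha$ be major. Write $f$ as a sum of $O(\nu^4)$ terms, each involving at most four of the $\nu$ factors of $\fr$. Condition on those factors and on the factors dividing $\fq$. Outside an event of probability $O(X^{-1/3})$, at least $\nu/3$ factors remain. As a function of their product, the sum involving $w$ expands in Hecke characters $\psi$ modulo $\fq$. The coefficients have total size $X(HY)^{O(1)}$, and frequencies beyond $(HY)^{O(1)}$ are negligible. By GRH, the mean of $\psi$ over $\mathcal P$ is at most $y^{-1/3}$ in modulus, unless $\psi=N^{it}$ with $|t|\leq y$. Since $y^{-\nu/9}\leq X^{-1/20}$, we may keep only the characters $N^{it}$, and weight them by $\hat\vartheta(t)$. This amounts to smoothing $\log N\fr$ by $\vartheta$, letting $a$ be uniformly distributed at infinity subject to its norm, and replacing the additive character by its mean $c_\fq(\fr)/\varphi(\fq)$ over local units. Poisson summation gives the same expression for $w^\sharp$. This proves \eqref{unif} for major $\alpha$.

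Let $\alpha$ be minor. By Poisson summation, the sum involving $w^\sharp$ is at most $XY^{O(1)}H^{-1/2}$. To treat $w$, split $\fr$ into two halves. By Minkowski's theorem, the first half times one of $Y^{O(1)}$ small ideals has a generator $a'$ with all $|a'_v|=X^{1/16}Y^{O(1)}$. Write $a=a'a''$ and separate variables in $V$ by Mellin inversion. We obtain a combination, of total mass $Y^{O(1)}$, of bilinear sums of $e^{2\pi i\Tr(\alpha a'a'')}$ with bounded coefficients. Suppose the sum involving $w$ exceeds $X^{1-\eta_1}$. Two applications of the Cauchy--Schwarz inequality remove the coefficients. Weyl's inequality then gives a positive integer $q\leq X^{O(\eta_1)}$ such that all coefficients of the $\Z$-bilinear form $q\Tr(\alpha a'a'')$ are within $X^{O(\eta_1)-1/8}$ of integers. As the products $a'a''$ generate $\fd$, this makes $\alpha$ major if $\eta_1$ is small. So \eqref{unif} holds.

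In both systems, the forms other than a given $\ell_i$ split into two groups, neither of which has $\ell_i$ in its span. The generalized von Neumann inequality for systems of complexity one \cite{GT} therefore applies. Since our functions and coefficients are bounded by $Y^{O(1)}$, its two Cauchy--Schwarz steps lose only a factor $Y^{O(1)}$. By \eqref{unif}, we may thus replace each $w_i$ by $w_i^\sharp$. Poisson summation over $\Lambda$ now gives the stated formula, with $\mathfrak S$ replaced by
$$\sum_{N\fq_1,\dots,N\fq_s\leq H}\E_z\prod_i\frac{c_{\fq_i}(\fr_i)\,c_{\fq_i}(\ell_i(z)\fd_i^{-1})}{\varphi(\fq_i)}.$$
The complete series is the Euler product $\mathfrak S$. Because the $\fr_i$ are coprime, only squarefree $\fq_i$ contribute. The non-constant terms at $\fp$ are $O(1)$ if $\fp$ is exceptional. Otherwise, by pairwise independence of the forms, they are $O(N\fp^{-1})$ if $\fp\mid\prod\fr_i$ and $O(N\fp^{-2})$ if not. Rankin's trick bounds the tail by $H^{-1/2}Y^{O(1)}$.
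\end{proof}

\section{From smooth numbers to polylogarithms}

\subsection{Sampling}\label{samp}
We use \eqref{I} with $X_1=X_3=X$ and $X_2=XY^{10}$. Let $p\leq Y$ be an odd prime, or $p=1$. Let $S=S_1\sqcup S_2\sqcup S_3$ be a set of at most $y^4$ primes of norm at most $Y$, containing those above $2$ and none above $p$. We assume that $S_i$ contains $\mathcal P_i$, after the permitted deletions. Call $x\in K$ \emph{admissible} if
\begin{equation}\label{adm}
(x)=\mathfrak a_1/\mathfrak a_3,\qquad(1-x)=\mathfrak a_2/\mathfrak a_3,\qquad x\equiv-1\bmod p,
\end{equation}
where $\mathfrak a_i$ is an integral ideal supported on $S_i$.

A \emph{trial} is the following experiment. Let $\fd_i$ be the product of the primes of $S_i$ above $2$ and of at most four further random primes of $S_i$, repetitions being allowed. Put
$$\Lambda=\{(a,c):\ a\in\fd_1,\ c-a\in\fd_2,\ c\in\fd_3,\ a+c\in p\OO\}.$$
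Choose random powers of two of size $X^{1/8}Y^{O(1)}$ as bounds for the $|a_v|$ and $|c_v|$, and choose $(a,c)\in\Lambda$ uniformly within these bounds. Output $x=a/c$ if it is admissible. A trial takes time $y^{O(1)}$.

To an admissible $x$ we attach the numbers
$$e_\fp=v_\fp(\mathfrak a_1\mathfrak a_2\mathfrak a_3),\quad\lambda_v=\log|x_v|,\quad\mu_v=\log|1-x_v|,\quad\pi_{i,v}=P_i(x_v)\quad(2\leq i\leq4).$$
They form a point in the real vector space $E$ cut out by the product formulas for $x$ and $1-x$. We regard $x$ and $1-x$ as linear maps $E\to U_S\otimes\R$.

\begin{lemma}\label{anti}
Let $\Psi\neq0$ be a polynomial of degree at most $4$ on $E$ that is affine on each fibre of $x$. With probability at least $y^{-O(1)}$, a trial outputs a point where $\Psi\neq0$.
\end{lemma}

\begin{proof}
For distinct complex places $v,v'$, let $E_{v,v'}\subset E$ be given by
$$\mu_v=0,\qquad\mu_{v'}=\lambda_{v'},\qquad\pi_{i,v}=\pi_{i,v'}=0.$$
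As coordinates on $E_{v,v'}$ we take the $e_\fp$ and the values of $\lambda,\mu,\pi$ at the two other places $v_3,v_4$. There
$$\Psi=\sum_gg\cdot R_g(e),$$
where $g$ runs over the monomials of degree at most $4$ in the latter variables. Each $E_{v,v'}$ meets every fibre of $x$, and the directions of these intersections together span the direction of the fibre. Since $\Psi$ is affine on fibres, its largest coefficient $\|\Psi\|$ is at most $y^{O(1)}$ times the largest coefficient of any $R_g$, for any $(v,v')$.

Fix $(v,v')$, and a smooth probability density $\gamma$ with compact support in $(\mathbb C\setminus\{0,1\})^2$. Consider the region where $(x_{v_3},x_{v_4})$ lies in this support, the $|(c-a)_{v''}|$ are comparable for all places $v''$, and $t_i=\log X_i+O(1)$. Since $X_2=XY^{10}$, it has a part on which $|x_v|$ and $|x_{v'}|^{-1}$ are $O(Y^{-2})$. On that part we may use as coordinates $t_1,t_2,t_3$, $x_{v_3},x_{v_4}$, the arguments of $x_v,x_{v'}$, and $(c-a)/N(c-a)^{1/8}$. Their Jacobian with respect to multiplicative Haar measure in $(a,c)$ is bounded above and below. Choose a weight $W\geq0$ such that $W\,dz$ is a product measure in these coordinates, with factor $\gamma$ and with $\kappa(W)\asymp Na\,Nc$.

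Let $\mathbb P_\fd$ be the probability measure on $\Lambda$ proportional to $W\prod w_i$, with $f_i=1$. Direct computation of the local factors gives
$$\mathfrak S=\sigma_\fd\prod_{\fp\mid\fr_1\fr_2\fr_3}\frac{N\fp-1}{N\fp-2},\qquad\sigma_\fd\asymp1.$$
By Proposition \ref{count} and the bound $w_i\leq y^{O(1)}$, the measure $\mathbb P_\fd$ is at most $y^{O(1)}$ times the distribution of a trial. Its points are admissible, lie within $O(1/Y)$ of $E_{v,v'}$, and have coordinates $O(\log X)$.

The functions $\log|z|$, $\log|1-z|$, $P_2$, $P_3$, $P_4$ are real analytic and algebraically independent \cite{Br}. So the monomials $g$ have a dual family $g^*$ of smooth functions in $L^2(\gamma)$. Suppose that a trial gives $\Psi\neq0$ with probability $\ep$. Then $\E_\fd(\Psi g^*)\ll\ep y^{O(1)}\|\Psi\|$. Evaluating the same expectation by Proposition \ref{count}, with weight $Wg^*$, we find
\begin{equation}\label{mean}
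\E'R_g\big(e(\fd)+e(\fr)\big)\ll(\ep+Y^{-1})\,y^{O(1)}\|\Psi\|.
\end{equation}
Here $\E'$ is the expectation over the $\fr_i$, reweighted by $\mathfrak S/\sigma_\fd$.

Now fix a monomial in the $e_\fp$. Delete its primes from the $\mathcal P_i$, and let $\fd$ vary only at those primes. Then $\E'$ does not depend on $\fd$. The corresponding finite difference of the left-hand side of \eqref{mean} is a positive integer times the coefficient of our monomial in $R_g$, plus a combination, of total size $y^{O(1)}$, of coefficients of higher degree. By descending induction on the degree, all coefficients of $R_g$ satisfy the bound \eqref{mean}. Hence $1\leq(\ep+Y^{-1})y^{O(1)}$, and the lemma follows since $y=Y^{o(1)}$.
\end{proof}

\subsection{A spanning set}
Let $V_2$ be the kernel of $\delta$ on $\LL_2$, and for $j=3,4$ let
$$V_j=\{\xi\in\LL_j:\ \delta\xi\in V_{j-1}\wedge U_{S_1}\}.$$

\begin{proposition}\label{span}
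After $y^{O(1)}$ trials the following holds with probability at least $1-e^{-y}$. For $j=2,3,4$, every $\xi\in V_j$ can be written in terms of the outputs $x_k$ as
\begin{equation}\label{comb}
\xi=\sum_kn_k\{x_k\}_j,\qquad n_k\in\Q,\qquad\sum_kn_kx_k=0\ \text{in }\LL_1.
\end{equation}
\end{proposition}

\begin{proof}
On the span of $V_j$ and the $\{x\}_j$ with $x$ admissible, iterating $\delta$ gives maps to $\LL_i\otimes\mathrm{Sym}^{j-i}U_S$ for $2\leq i\leq j$, and to $\wedge^2U_S\otimes\mathrm{Sym}^{j-2}U_S$, all tensored with $\Q$. Compose the former with the $P_v$. By (M2) and induction, the resulting map $\iota$ is injective, also after extending scalars to $\R$. So it suffices to show that $(\iota\xi,0)$ lies in the real span of the $(\iota\{x_k\}_j,x_k)$.

If not, some linear form $\Phi$ vanishes on these vectors but not on $(\iota\xi,0)$. The function $\Psi=\Phi(\iota\{x\}_j,x)$ is a polynomial as in Lemma \ref{anti}. Its coefficient of $\pi_{i,v}$ is the $(i,v)$-component of $\Phi$ evaluated at $x^{\otimes(j-i)}$. If $\Psi=0$, all these components vanish on $\mathrm{Sym}^{j-i}U_{S_1}$. Since the last component of $\iota\xi$ is zero, this would give $\Phi(\iota\xi,0)=0$. Thus $\Psi\neq0$, and the next trial enlarges the span with probability $y^{-O(1)}$. The dimension is $y^{O(1)}$, so the result follows.
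\end{proof}

\section{Computing with polylogarithms}

To solve \eqref{comb} we must decide exactly whether a regulator vanishes. This requires a lower bound for non-zero regulators, which we obtain from an upper bound for $K_2$.

\subsection{A bound for $K_2$}

\begin{proposition}\label{k2}
One has $\log|K_2(\OO)|\leq y^{O(1)}$.
\end{proposition}

\begin{proof}
Let $S$ consist of all primes of norm at most $y^3$, and let $\mathcal J\subset K_2(K)$ be generated by the symbols of $S$-units.

We first bound $|\mathcal J|$. Let $\Phi$ be a real alternating form on $U_S$ that kills all $x\wedge(1-x)$ with $x,1-x\in U_S$ of height $X^{O(1)}$. By Lemma \ref{anti}, $\Phi(x,1-x)$ vanishes identically on $E$ for every partition of $S$ allowed in \S\ref{samp}. Hence $\Phi(U_{S_1},U_{S_2})=0$. Any two distinct primes can be placed in $S_1$ and $S_2$, so $\Phi=0$. These Steinberg relations therefore have full rank. Since non-torsion $S$-units have logarithmic height $\gg1$, Hadamard's inequality gives $\log|\mathcal J|\leq y^{O(1)}$.

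It remains to show that $K_2(\OO)\subset\mathcal J$. By Groenewegen's effective form \cite{Gr} of the theorem of Bass and Tate, $K_2(\OO)$ lies in the group generated by symbols of numbers whose prime factors have norm $\ll|\operatorname{disc}K|^{3/2}$, hence at most $Y$. Let $\fp\notin S$ have norm at most $Y$. The estimate for Hecke characters used in Proposition \ref{count} shows that every Arakelov ray class of degree zero modulo $\fp$ contains a divisor of size $O(\log Y)$ supported on $S$ and infinity. In particular, $\fp$ has a generator $\pi$ in the ring of $S$-integers. Moreover, the group $U^1$ of $S$-units congruent to $1$ modulo $\fp$ is generated by small elements. Indeed, cut the divisor of a given element into steps of size $O(\log Y)$, and correct each partial sum by such a representative.

For two such primes $\fp\neq\fp'$, a point in the support of a suitable $\mathbb P_\fd$ has $x\in\pi U_S$ and $1-x\in\pi'U_S$. This eliminates $\{\pi,\pi'\}$, and we also have $\{\pi,\pi\}=\{-1,\pi\}$. Thus any element of $K_2(\OO)$ is, modulo $\mathcal J$, a product of symbols $\{u,\pi\}$ with $u\in U_S$, one for each $\fp$. Since its tame symbols vanish, $u\in U^1$. So it suffices to prove that $\{u,\pi\}\in\mathcal J$ for small $u\in U^1$.

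We apply Proposition \ref{count} to \eqref{II}. Start with the lattice $a\equiv b\equiv c\bmod\fp$ in $\OO^3$, and choose a small vector $z_0$ in it on which no form vanishes. At the primes $\fq$ of norm less than $7$, replace $\Lambda_\fq$ by $\OO_\fq z_0+\fq^h\Lambda_\fq$, with $h=O(\log Y)$ so large that each $\ell_i(z_0)$ generates $\fd_i$ locally. At every other prime, six non-zero forms have a common non-zero. Hence $\mathfrak S\geq Y^{-O(1)}$.

To construct a weight, assign one complex place to each of the last three forms, and work at that place near a point where only this form vanishes. At the fourth place, let $|c|\ll|b|\ll|a|$, the ratios being large powers of $Y$. Then $(t_1,\dots,t_6)$ is within $O(1/Y)$, in $C^1$ norm, of an invertible affine function of six independent coordinates, namely the logarithmic moduli of the three nearly vanishing forms and of $a,b,c$ at the fourth place. For suitable $X_i$, this gives a weight $W\geq0$ with $\kappa(W)\geq X^3Y^{-O(1)}$.

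The count is therefore positive. We obtain $a,b,c\in U_S$ such that each of $x=uc/a$, $a/b$, $b/c$ satisfies $1-x\in\pi U_S$. Then $\{x,\pi\}\in\mathcal J$, and the product of the three numbers is $u$.
\end{proof}

\subsection{Linear relations}

\begin{lemma}\label{rel}
Given a Galois stable list of $y^{O(1)}$ numbers $x_k\in K\setminus\{0,1\}$ of height $X^{O(1)}$, one can find all rational linear relations among the $\{x_k\}_j$ in time $y^{O(1)}$, provided that $j\leq2$, or that $j=3$ and $K=K''$.
\end{lemma}

\begin{proof}
Multiplicative relations among algebraic numbers can be found in polynomial time \cite{Ge}. By induction on $j$ we may thus find, in each $\psi$-eigenspace, a basis for the formal combinations with vanishing cobracket, having integer coefficients of size $\exp(y^{O(1)})$. Their values lie on a line. We claim that they are integer multiples of an element with regulator at least $\exp(-y^{O(1)})$. Granting this, numerical values of $P_j$ and continued fractions give their exact ratios.

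For $j=2$, the line is $K_3(F')\otimes\Q$ for an imaginary quadratic field $F'\subset K$. By Suslin's theorem and transfer, our values lie in $K_3(F')$ up to a bounded denominator. By Lichtenbaum's formula, which is a theorem for $F'$ \cite[\S2]{BJ}, a generator has regulator $\asymp|\zeta_{F'}'(-1)|/|K_2(\OO_{F'})|\gg1/|K_2(\OO_{F'})|$. The kernel of $K_2(\OO_{F'})\to K_2(\OO)$ is killed by $4$, and has rank $O(\log D)$ by Tate's formula. So Proposition \ref{k2} proves the claim.

For $j=3$ and $K=K''$, the line comes from the fixed field $\Q(\sqrt2,\sqrt3)$. By (M3), Lemma \ref{res} and corestriction, our values lie in $K_5$ of that field up to a bounded denominator.
\end{proof}

\subsection{Four motivic elements}\label{four}
Let $\zeta=\{-1\}_3$. We consider two choices of a character $\psi$ and an element $\beta\in V_2$ of character $\chi\psi$:
\begin{align*}
&\text{Case 1:}&&K=K',&&\psi=\chi\chi_{-4},&&\beta=\{\sqrt{-1}\}_2;\\
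&\text{Case 2:}&&K=K'',&&\psi=1,&&\beta\text{ generates }K_3(F)\text{ modulo torsion}.
\end{align*}
For $u\in\LL_1$ of character $\psi$, (M1) gives a unique $M(u)\in\LL_3$ of character $\chi$ with
$$\delta M(u)=\beta\wedge u.$$
In Case 2, let also $u'\in\LL_1$ have character $\chi$. There are Galois invariant elements, defined over $F$, such that
\begin{gather*}
\delta M'(u')=\beta\wedge u',\qquad\delta M_0(u)=\zeta\wedge u,\\
\delta M(u,u')=M(u)\wedge u'+M'(u')\wedge u.
\end{gather*}
They are unique, except that one may add $t\zeta$ to $M'(u')$ and $tM_0(u)$ to $M(u,u')$. We extend the notation linearly to $p$-adic coefficients.

\begin{corollary}\label{comp}
Let $u,u'$ be given by expressions of length $y^{O(1)}$, and be supported above $(\log D)^{O(1)}$ rational primes below $Y^{1/2}$. The following can be done in time $y^{O(1)}$.

\emph{(a)} In Case 1, write $M(u)$ as a rational combination of elements $\{x\}_3$.

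\emph{(b)} In Case 2, for a prime $p_0<p\leq D^3$ outside the support, compute $\per M_0(u)$ and $t_0\per M(u,u')$ to any given precision of $y^{O(1)}$ digits. Here $t_0\neq0$ is a rational number of height $\exp(y^{O(1)})$, independent of $u,u'$.
\end{corollary}

\begin{proof}
Put the primes in the support into $S_1$. Our elements then lie in the spaces $V_j$. By Proposition \ref{span} and Lemma \ref{rel}, we can find, weight by weight, combinations as in \eqref{comb} with the required cobrackets. Projecting to the appropriate eigenspace gives the elements themselves. In Case 2 we begin by finding a non-zero element $t_0\beta$ of the $\chi$-part of $V_2$, once and for all.

For (b), all arguments satisfy $x\equiv-1\bmod p$, so
$$\mathrm{Li}_j(x)=\sum_{r\geq0}\mathrm{Li}_{j-r}(-1)\frac{\log^rx}{r!}.$$
Here $\mathrm{Li}_4(-1)=\mathrm{Li}_2(-1)=0$, $\mathrm{Li}_1(-1)=-\log2$, and $\mathrm{Li}_j(-1)\in\Z[1/2]$ for $j\leq0$. The only unknown constant, $\mathrm{Li}_3(-1)$, enters \eqref{coleman} with coefficient $\frac12\log x$. It cancels by the last condition in \eqref{comb}. What remains converges geometrically.
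\end{proof}

\section{Relation to Galois cohomology}

Fix $p$ with $p_0<p\leq D^3$. Since $p_0$ is large, the classes $\beta\in H^1(G_\Sigma,\Z_p(2)\chi\psi)$ and $\zeta\in H^1(G_\Sigma,\Z_p(3))$ are integral and non-zero modulo $p$. They define an extension
$$0\to T\oplus\Z_p(4)\psi\to\mathcal W\to\Z_p(1)\psi\to0.$$
Let $\mathcal E=\mathrm{Hom}(\mathcal W,\mu_p)$. It has the submodule $\F_p\psi$, with quotient $\F_p(-2)\chi\oplus\F_p(-3)\psi$.

\subsection{Generators}
Let $Q$ be a set of at most $\log^2D$ primes below $Y^{1/2}$. Call a prime $\ell\notin\Sigma\cup Q$ \emph{good} if $\ell^{12}\not\equiv1\bmod p$. Let $A$ consist of $\lceil\log^3D\rceil$ random primes below $Y^{1/2}$, and let $A_p$ be the set of good primes in $A$.

\begin{lemma}\label{cheb}
With probability at least $1-D^{-4}$, no non-zero class in $H^1(G_{\Sigma\cup Q},\mathcal E)$ is locally trivial at all primes of $A_p$.
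\end{lemma}

\begin{proof}
Let $G'$ be the kernel of the action on $\mathcal E$. The image of the action is an extension of an abelian group of order prime to $p$ by a submodule of $\F_p(2)\chi\psi\oplus\F_p(3)$. Neither character occurs in $\mathcal E$, so the image has trivial $H^1$ with coefficients in $\mathcal E$. A non-zero class $h$ therefore maps $G'$ onto a non-zero submodule. This submodule contains $\F_p\psi$, because $\beta$ and $\zeta$ are non-zero modulo $p$.

Let $\sigma$ satisfy $\psi(\sigma)=1$ and act non-trivially on $\F_p(12)$. Such elements have density at least $1/3$. Then $\F_p\psi$ maps isomorphically to $\mathcal E/(\sigma-1)\mathcal E$. So $h$ has non-zero image in this quotient on a proportion $1-1/p$ of $\sigma G'$. The field cut out by $h$ has degree $p^{O(1)}$ and is unramified outside $\Sigma\cup Q$. By the effective Chebotarev theorem \cite{LO}, a random prime below $Y^{1/2}$ is good and detects $h$ with probability at least $1/5$.

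Finally, $\dim H^1(G_{\Sigma\cup Q},\mathcal E)=O(\log^2D)$. Indeed, the local groups have bounded dimension. By duality and the main conjecture, the everywhere locally trivial classes for the three composition factors are controlled by a quadratic class number, by $L(-2,\chi)$ and by $L(-3,\psi)$, all of size $D^{O(1)}$. As long as undetected classes remain, each new prime lowers their dimension with probability at least $1/5$. The lemma follows.
\end{proof}

Assume from now on that the conclusion holds. Let $U$ be the $\psi$-part of the $A_p$-units of $K$, tensored with $\Z_p$. For $u\in U$, let $z_u=\beta\cup u$. Under the identification \eqref{Z}, it is represented up to sign by the reduction modulo $T$ of the cochain that realizes $M(u)$. It is unramified at a good prime $\ell$, since $\chi(\ell)\ell^2\not\equiv1\bmod p$. Thus $z_u\in\mathcal Z$. In Case 2, put
$$U^0=\{u\in U:\ \log_pu=0,\ \per M_0(u)=0\}.$$

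\begin{lemma}\label{gen}
Every element of $\mathcal Z$ equals $z_u$ for some $u\in U$ that is locally trivial at $\Sigma\cup Q$. In Case 2 one may take $u\in U^0$. In that case, moreover, $U^0$ maps onto $\F_q^\times\otimes\Z_p$ for each $q\in Q\setminus\Sigma$, one has $\log_pU=p\Z_p$, and $\per M_0(\ker\log_p)\supseteq p^4\Z_p$.
\end{lemma}

\begin{proof}
Let $G=G_{\Sigma\cup Q\cup A_p}$ and $\mathcal W^*=\mathrm{Hom}(\mathcal W,\mu_{p^\infty})$. At a good prime $\ell$, the group $H^0(\Q_\ell,\mathcal W^*)$ is divisible, so $H^1(\Q_\ell,\mathcal E)$ injects into $H^1(\Q_\ell,\mathcal W^*)$. Hence no class of order $p$ in $H^1(G,\mathcal W^*)$, and so no non-zero class, is trivial at all of $A_p$. By Poitou--Tate duality \cite[Chapter VIII]{NSW},
\begin{equation}\label{onto}
H^1(G,\mathcal W)\to\bigoplus_{\ell\in\Sigma\cup Q}H^1(\Q_\ell,\mathcal W)\quad\text{is onto},
\end{equation}
and $H^2(G,\mathcal W)$ injects into the sum of the local groups.

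An element $z\in H^2(G_\Sigma,T)$ is locally trivial everywhere, since $H^2(\Q_\ell,T)=0$ for $\ell\in\Sigma$. So it dies in $H^2(G,\mathcal W)$, and is the boundary of some $\tilde u\in H^1(G,\mathcal W/T)$. The local components of $\tilde u$ lift to $\mathcal W$. By \eqref{onto}, we may therefore take $\tilde u$ locally trivial at $\Sigma\cup Q$. Its image $u\in H^1(G,\Z_p(1)\psi)$ then lies in $U$, and $z=\pm z_u$. In Case 2, the corner entry of $\tilde u$ is $-M_0(u)$, so $u\in U^0$ by (M4).

The remaining assertions follow from \eqref{onto} by prescribing a local class at one prime and zero at the others. For the last one we use that the Bloch--Kato logarithm maps $H^1(\Q_p,\Z_p(4))$ onto $p^4\Z_p$ \cite[Theorem 4.2]{BK}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{two}\,\emph{(a)}]
We use Case 1 with $Q=\emptyset$. With high probability, a single random $A$ satisfies Lemma \ref{cheb} for all $p_0<p\leq D^3$. Compute generators of the $A$-units of $\Q(\sqrt D)$ by \cite{BPW}, and divide each by its conjugate. For every $p$, the $\Z_p$-span of the resulting numbers $u$ contains $U$. Apply Corollary \ref{comp}\,(a) to them, and output a common denominator $m$ of all the coefficients.

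If $p\nmid m$, then by (M3) each $M(u)$ is integral on $G^{(3)}$. By Lemma \ref{res}, $z_u=0$ for all $u\in U$. Then $\mathcal Z=0$ by Lemma \ref{gen}, so $p\nmid L(-2,\chi)$.
\end{proof}

\subsection{A reciprocity law}
We turn to Case 2. Choose $J$ with $D^3<p^J\leq D^6$, so that $p^J\mathcal Z=0$. The group $H^1(G_{\{p\}},\Z_p(-3))$ has positive rank by the Euler characteristic formula. Fix a class $c$ in it that is non-zero modulo $p$.

Let $Q$ consist of $\lfloor\log^2D\rfloor$ random primes $q=\pi\bar\pi<Y^{1/2}$, with $\pi\in\OO_F$ and $\pi\equiv1+p^J\bmod p^{J+1}$. They are found by testing random $\pi$. Then $q$ splits in $F$ and $v_p(q-1)=J$. Let $\phi_q$ be a Frobenius element.

The classes $c$ and $\beta$ modulo $p$, and any $z\in\mathcal Z$ of order $p$, cut out extensions of $F(\mu_p)$ with groups $\F_p(-3)$, $\F_p(2)\chi$ and $\F_p(3)\chi$. These characters differ from each other, and from $1$ and $\chi$. So the extensions are independent of each other and of the ray class fields of $F$. By the effective Chebotarev theorem, the following hold with high probability:
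\begin{gather}
\label{q1}c(\phi_q)\beta(\phi_q)\text{ is a unit for some }q\in Q,\\
\label{q2}z\mapsto\big(c(\phi_q)z(\phi_q)\big)_{q\in Q}\text{ is injective on }\mathcal Z.
\end{gather}

Choose also a prime $q_0=\pi_0\bar\pi_0<Y^{1/2}$ with $q_0\equiv4\bmod p$ such that $\pi_0/\bar\pi_0$ generates the $\chi$-part of the principal units at $p$. This can be arranged by a congruence on $\pi_0$ modulo $p^2$. For $q\in Q$ let
$$u'_q=(\pi/\bar\pi)(\pi_0/\bar\pi_0)^{s},$$
with $s\in\Z_p$ chosen so that $u'_q$ is locally trivial at $p$. Finally, choose $A$, and put $B_q(u)=\per M(u,u'_q)$. Let $\kappa_u$ denote the Kummer cocycle of $u$.

\begin{proposition}\label{recip}
There are $\lambda\in\Q_p$ with $v_p(\lambda)\geq J-4$ and units $\ep_q,\ep_q'$ such that, for all $u\in U^0$ and $q\in Q$,
$$\lambda B_q(u)\equiv c(\phi_q)\left(\ep_q\,z_u(\phi_q)+\ep'_q\,\frac{\kappa_u(\phi_q)\beta(\phi_q)}{p^J}\right)\pmod{\Z_p}.$$
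\end{proposition}

\begin{proof}
Write $u'=u'_q$. Let $\mathcal T$ be the tensor product of $\Z_p(2)\chi$ with the Kummer extensions of $u$ and $u'$. It has a basis $e,f,f',g$, corresponding to the graded pieces $\Z_p(2)\chi$, $T$, $\Z_p(3)$, $\Z_p(4)$.

The obstructions to lifting $\beta$ to $\mathcal T/\Z_pg$ are $z_u$ and $\beta\cup u'$. The first is killed by $p^J$. So is the second. Indeed, as $K_4(\Z)=0$, it is determined by its residues in the groups $\Z_p/(\ell^2-1)$. These vanish for $\ell\neq q$, since $u'$ is locally trivial at $\ell\mid D$ and the groups are zero for $\ell=2,q_0$. Thus $p^J\beta$ lifts to $\mathcal T/\Z_pg$. Since $H^2(\Q_p(4))=0$, we obtain a cocycle
$$C=C_ee+C_ff+C_{f'}f'+C_gg$$
with values in $\mathcal T\otimes\Q_p$, where $C_e=p^J\beta$ and $C_f,C_{f'}$ are integral. Then $C_g$ modulo $\Z_p$ is a cocycle $\bar C$ with values in $\Q_p/\Z_p(4)$, and $p^{-J}C_f$ represents $\pm z_u$. We apply the reciprocity law
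$$\sum_\ell\langle\bar C,c\rangle_\ell=0.$$

At $p$, the module $\mathcal T$ splits, so $C_g$ defines a class in $H^1(\Q_p,\Q_p(4))$. Globally, $H^1(\Q_p(3)\chi)$ and $H^1(\Q_p(4))$ vanish, while $H^1(\Q_p(3))=\Q_p\zeta$. Hence $C$ is the realization of the extension with entries
$$p^J\big(\beta,M(u),M'(u'),M(u,u')\big)+t\big(0,0,\zeta,M_0(u)\big)$$
for some $t\in\Q_p$. (That realization descends from $F$ to $\Q$, since the entries lie in the appropriate eigenspaces.) As $u\in U^0$, (M4) shows that the Bloch--Kato logarithm of $C_g$ is $\pm p^JB_q(u)$. Pairing with $c$ is a fixed integral linear form on $H^1(\Q_p,\Z_p(4))$, which the logarithm identifies with $p^4\Z_p$. So the term at $p$ is $\lambda B_q(u)$, with $\lambda$ as stated.

At $q_0$ and the primes of $A_p$, the class $c$ is locally trivial, because $\ell^3\not\equiv1\bmod p$. At any other prime $\ell\neq p,q$, the pro-$p$ part of inertia acts trivially on $\mathcal T$, and $C$ vanishes on it by comparison of Frobenius eigenvalues. So both classes are unramified there. None of these primes contributes.

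At $q$, choose a generator $\tau$ of pro-$p$ inertia with $\kappa_{u'}(\tau)=1$, and let $\phi=\phi_q$. Then $\tau$ fixes $f'$ and $g$, and
$$\tau e=e+f',\qquad\tau f=f+g,\qquad\phi f'=q^3(f'+\kappa_u(\phi)g),\qquad\phi g=q^4g.$$
As before, $C_e(\tau)=C_f(\tau)=0$. The relation $\phi\tau=\tau^q\phi$ gives
$$(\phi-q)C(\tau)=(\tau^q-1)C(\phi)=q\big(C_e(\phi)f'+C_f(\phi)g\big).$$
Solving, we find
$$C_g(\tau)=\frac{C_f(\phi)}{q^3-1}-\frac{q^2p^J\kappa_u(\phi)\beta(\phi)}{(q^2-1)(q^3-1)}.$$
Since $c$ is unramified at $q$, the local pairing is $c(\phi)C_g(\tau)$ times a unit depending only on $q$. Both $q^2-1$ and $q^3-1$ have valuation $J$, and the result follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{two}\,\emph{(b)}]
By Corollary \ref{comp}\,(b), we can compute the linear forms $\log_p$, $\per M_0$ and $t_0B_q$ on $U=\Z_p^{A_p}$ to $y^{O(1)}$ digits. By the last two assertions of Lemma \ref{gen}, this determines $U^0$ with the loss of only $O(1)$ digits beyond the denominators of these forms.

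By Proposition \ref{recip}, $v_p(\lambda B_q(u))\geq-J$ on $U^0$. By \eqref{q1} and Lemma \ref{gen}, equality occurs. The least valuation of $t_0B_q(u)$ therefore determines $\lambda/t_0$ up to a unit. This valuation is at most $y^{O(1)}$, so our precision suffices to find it.

Using discrete logarithms in the fields $\F_q$ \cite{P}, compute the submodule of $U^0$ on which $\kappa_u(\phi_q)\equiv0\bmod p^J$ for all $q\in Q$. By Lemma \ref{gen}, it maps onto $\mathcal Z$. By Proposition \ref{recip} and \eqref{q2}, its image under
$$u\mapsto(\lambda B_q(u))_{q\in Q}\in(\Q_p/\Z_p)^Q$$
is isomorphic to $\mathcal Z$. A Smith normal form gives its structure.
\end{proof}

\section{Seven squares}

\begin{proof}[Proof of Theorem \ref{main}]
Factor $n$ in time $\mathbf L(n)^{O(1)}$ \cite{P}, and let $F=\Q(\sqrt{-n})$. The sum of seven squares is alone in its genus. Siegel's formula and the functional equation
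\begin{equation}\label{fe}
L(3,\chi)=-2\pi^3D^{-5/2}L(-2,\chi)
\end{equation}
give the general form of \eqref{seven},
$$\square_7(n)=-1008\left(\frac nD\right)^{5/2}L(-2,\chi)\prod_{\ell\mid2n}\delta_\ell(n)\,\frac{1-\chi(\ell)\ell^{-3}}{1-\ell^{-6}}.$$
The local densities $\delta_\ell(n)$ are explicit finite sums; cf.\ \cite{C}. So it remains to find $L(-2,\chi)$, and we may assume that $D$ is large.

Let $m$ be the output of Theorem \ref{two}\,(a); it has $\mathbf L(D)^{O(1)}$ digits. By \cite[Theorem~1.1]{LPP1}, the prime factors of $m$ up to a bound $b$ can be found probabilistically in time
$$\exp\big(O((\log b)^{2/3}(\log\log b)^{1/3})\big)(\log m)^{O(1)}.$$
Take $b=D^3$, and apply Theorem \ref{two}\,(b) to each prime factor above $p_0$, reducing the error probability by repetition. This gives $L(-2,\chi)$ up to a factor, less than $D^3$, that is composed of primes at most $p_0$.

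There are $(\log D)^{O(1)}$ candidates for that factor. By Baker's theorem \cite{BW}, their logarithms are at least $(\log D)^{-O(1)}$ apart. By \eqref{fe}, the first $(\log D)^{O(1)}$ terms of the series $\sum\chi(a)a^{-3}$ single out the correct one.
\end{proof}

\end{document}
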